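\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ov}{\overline}

\newtheorem{thm}{Theorem}
\newtheorem*{thmIIa}{Theorem 2$'$}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title{Motivic Segre classes and alternating signs}
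\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The motivic Segre classes of Schubert cells deform the Schubert basis of
  the equivariant $K$-theory of a flag variety $G/P$. We prove, for all $G$
  and $P$, that their structure constants have alternating signs. Up to
  sign, each constant is a finite sum of explicit products over sets of
  positive roots, with Hodge numbers as multiplicities. The positivity
  theorems of Graham, Brion, Anderson--Griffeth--Miller, and
  Sch\"urmann--Simpson--Wang for Schubert structure constants are
  specializations, as is the alternation of $K$-theoretic quiver
  coefficients. We also obtain a deformation with alternating signs of the
  splitting formula for Grothendieck polynomials.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be a complex semisimple group of adjoint type, with opposite Borel
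subgroups $B$ and $B^-$, maximal torus $T=B\cap B^-$, and positive roots
$\Phi^+$. Let $X=G/P$, where $P\supset B$ is parabolic. Each minimal coset
representative $w\in W^P$ gives a Schubert cell $C_w=BwP/P$ of dimension
$\ell(w)$ and an opposite cell $C^w=B^-wP/P$ of codimension $\ell(w)$. We
write $X_w$ and $X^w$ for their closures.

For an equivariant vector bundle $E$ put
$\lambda(E)=\sum_p(-q)^p[\wedge^pE]$. Suppose that $A\subset X$ is a smooth,
irreducible, $T$-stable, locally closed subvariety. Choose an equivariant
smooth projective compactification $Z$ of $A$ such that $D=Z\smallsetminus A$
is a simple normal crossing divisor and the inclusion extends to a map
$f:Z\to X$. The classes
\[
  \MC_!(A)=f_*\bigl(\lambda(\Omega_Z(\log D))\cdot[\O_Z(-D)]\bigr)
  \quad\text{and}\quad
  \MC_*(A)=f_*\,\lambda(\Omega_Z(\log D))
\]
in $K_T(X)[q]$ do not depend on this choice. The first is the equivariant
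motivic Chern class of $A$ \cite{BSY10,AMSS,FRW}, in the variable $y=-q$, and
the second is its Serre dual up to a power of $q$. The {\em motivic Segre
classes} of the Schubert cells are
\[
  S^w=\MC_*(C^w)/\lambda(\Omega_X)
  \quad\text{and}\quad
  S^w_!=\MC_!(C^w)/\lambda(\Omega_X)\,.
\]
Both normalizations are in use. Each family is a basis of $K_T(X)\otimes R$,
where $R$ is obtained from $K_T(\mathrm{pt})[q^{\pm1}]$ by inverting
$1-qe^\beta$ for all roots $\beta$. We study the structure constants defined
by
\[
  S^u\cdot S^v=\sum_w c^w_{uv}\,S^w\,.
\]
At $q=0$ the class $S^w$ becomes $[\O_{X^w}]$, so in type A the $c^w_{uv}$
deform the structure constants of double Grothendieck polynomials.

To describe their signs we use the following elements of $R$. A {\em basic
term} is a product
\begin{equation}\label{eqn:term}
  q^k\,e^{-\gamma}\,\prod_{\beta\in I}\frac{e^{-\beta}-1}{1-qe^{-\beta}}\,
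  \prod_{\beta\in J}\frac{1-q}{1-qe^{-\beta}}\,,
\end{equation}
where $k\in\Z$, the sets $I,J\subset\Phi^+$ are disjoint, and $\gamma$ is an
element of the root lattice of the form $\sum_{\beta\in J}s_\beta\,\beta$
with $0<s_\beta<1$. For $d\in\Z$, let $\cP_d$ be the set of finite sums of
basic terms with $0\leq k\leq d+|I|$. Every basic term is positive at the
real points where $0<q<1$ and $1<e^{-\beta}<1/q$ for all $\beta\in\Phi^+$.
In particular, a non-empty sum of basic terms is never zero.

\begin{thm}\label{thm:main}
  Let $u,v,w\in W^P$ and set $d=\ell(w)-\ell(u)-\ell(v)$. Then
  \[ (-1)^d\,c^w_{uv}\ \in\ \cP_d\,. \]
  The same is true for the structure constants of the basis $\{S^w_!\}$.
\end{thm}

For example, let $X={\mathbb P}^1$, with root $\alpha$ and reflection $s$,
and put $\epsilon=(e^{-\alpha}-1)/(1-qe^{-\alpha})$. Then
$c^s_{ss}=-\epsilon$, $c^s_{1s}=1+q\epsilon$, and
$c^s_{11}=-(q+q^2\epsilon)$.

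Buch, Kresch, Tamvakis, and Yong \cite{BKTY} proved that the $K$-theoretic
quiver coefficients of universal Grothendieck polynomials alternate in sign,
and Buch \cite{buch} and Miller \cite{miller} extended this to all
equioriented quiver coefficients. These numbers are Schubert structure
constants \cite{BSY05}, so their signs are an instance of Brion's theorem
\cite{brion} on $K(G/P)$. That theorem has since been generalized in two
directions. Anderson, Griffeth, and Miller \cite{AGM} treated $K_T(G/P)$,
which also contains Graham's theorem \cite{graham} on equivariant cohomology.
Sch\"urmann, Simpson, and Wang \cite{SSW} treated the Segre classes of
Schubert cells, without the torus action.

Theorem \ref{thm:main} contains both generalizations. Positivity of this
kind was brought out by Knutson and Zinn-Justin \cite{KZJ}, who interpret the
motivic Segre classes as stable envelopes on $T^*X$ and multiply them with
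puzzles when $X$ is a flag variety of type A with few steps; see also
\cite{gandhi}. To our knowledge, the equivariant statement was not known for
general $G/P$, even in its cohomological limit, where Su \cite{su} has given
a formula involving signs. At $q=0$ the theorem sharpens that of \cite{AGM},
because no root is repeated in a basic term. Square-free positivity in
equivariant cohomology is due to Anderson \cite{anderson}.

We deduce Theorem \ref{thm:main} from a slightly more general form of the
next result, which requires nothing of the singularities of $\ov A$.

\begin{thm}[Expansion theorem]\label{thm:expand}
  Let $A\subset X$ be as above, of dimension $m$, and assume that $A$ is an
  affine variety. Write
  \[
    \MC_!(A)=\sum_u c_u\,\MC_!(C_u)\quad\text{and}\quad
    \MC_*(A)=\sum_u c'_u\,\MC_*(C_u)\,.
  \]
  Then $(-1)^{m-\ell(u)}c_u$ and $(-1)^{m-\ell(u)}c'_u$ belong to
  $\cP_{m-\ell(u)}$.
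\end{thm}

The proof has two steps. We first intersect $A$ with all the translates of
$C^u$ by the unipotent radical $U$ of $B$, and show that the cohomology of
these intersections forms a single equivariant Hodge module on the affine
space $U$. We then compute the Hilbert series of this module by taking nearby
and vanishing cycles along the coordinate hyperplanes of $U$, one root at a
time. Each root contributes one of three factors, and these make up the
products \eqref{eqn:term}.

The use of $B$ to obtain equivariant transversality goes back to
\cite{graham,AGM}, and treating the roots one at a time has a counterpart for
cycles in \cite{anderson,gaoxiong}. Applying Artin's vanishing theorem from
two sides is the idea of \cite{SSW}, where it is used for a single general
translate. The compatibility of motivic Chern classes with nearby cycles was
studied by Sch\"urmann \cite{schurmann}. Our argument identifies the
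multiplicities of the basic terms as Hodge numbers. It does not give a
combinatorial rule for them.

Section \ref{sec:segre} collects the formal properties of motivic Segre
classes. The Hilbert series is computed in Section \ref{sec:hodge}, and the
expansion theorem is proved in Section \ref{sec:expand}. Section
\ref{sec:main} contains the proof of Theorem \ref{thm:main} and its
specializations. Splitting formulas are the subject of Section
\ref{sec:split}.

\section{Motivic Segre classes}\label{sec:segre}

Set $n=\dim X$. All equivariant $K$-groups will be taken with coefficients in
$R$. The restriction of $\lambda(\Omega_X)$ to each fixed point is a product
of factors $1-qe^\beta$. Since $K_T(X)$ is a finite free algebra over the
coefficients, it follows that $\lambda(\Omega_X)$ is invertible. No power of
$q$ has to be inverted for this, so $S^w$ and $S^w_!$ are regular at $q=0$.
We write $\langle a,b\rangle=\chi_T(X,a\cdot b)$.

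A {\em log triple} $\bZ=(Z,D',D'')$ consists of a smooth quasi-projective
$T$-variety $Z$ of pure dimension $m$, together with $T$-stable divisors such
that $D=D'+D''$ is reduced with simple normal crossings. Its {\em strata} are
$Z$ and the intersections of components of $D$. The {\em opposite} triple is
$\bZ^\vee=(Z,D'',D')$. Let $j'$ and $j''$ be the inclusions of the
complements of $D'$ and $D''$, and define
\[
  [\bZ]=\lambda(\Omega_Z(\log D))\cdot[\O_Z(-D')]
  \quad\text{and}\quad
  \cL_\bZ=j'_!\Q\otimes Rj''_*\Q\,[m]\,.
\]
In local analytic coordinates, $\cL_\bZ$ is an external product of complexes
on discs. Hence it is perverse, it is the extension by zero of its
restriction to the complement of $D'$, and it is the derived direct image of
its restriction to the complement of any union of components of $D''$.

\begin{lemma}\label{lemma:product}
  Let $\bZ_1$ and $\bZ_2$ be log triples with equivariant maps
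  $f_i:Z_i\to X$, where $f_1$ is proper. Assume that each stratum of $\bZ_1$
  is transverse over $X$ to each stratum of $\bZ_2$. Then $Z=Z_1\times_XZ_2$,
  with the divisors $p_1^*D_1'+p_2^*D_2'$ and $p_1^*D_1''+p_2^*D_2''$, is a
  log triple $\bZ$ of dimension $\dim Z_1+\dim Z_2-n$, and we have
  \begin{align}
    p_{2*}[\bZ]&=[\bZ_2]\cdot f_2^*\bigl(f_{1*}[\bZ_1]/\lambda(\Omega_X)\bigr)\,,
      \label{eqn:prodK}\\
    Rp_{2*}\cL_\bZ&\cong\cL_{\bZ_2}\otimes f_2^*\,Rf_{1*}\cL_{\bZ_1}\,[-n]\,.
      \label{eqn:prodL}
  \end{align}
\end{lemma}
\begin{proof}
  The inverse image $Z$ of the diagonal of $X$ is smooth of codimension $n$
  in $Z_1\times Z_2$, and it is transverse to all products of strata. This
  gives the first assertion, and an exact sequence of vector bundles
  \[
    0\to p_2^*f_2^*\,\Omega_X\to p_1^*\Omega_{Z_1}(\log D_1)\oplus
    p_2^*\Omega_{Z_2}(\log D_2)\to\Omega_Z(\log D)\to0\,.
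  \]
  The maps $f_1$ and $f_2$ are Tor-independent, so \eqref{eqn:prodK} follows
  by base change and the projection formula. Local equations for the
  components of $D_1$ and $D_2$ pull back to part of a coordinate system on
  $Z$, so $\cL_\bZ\cong p_1^*\cL_{\bZ_1}\otimes p_2^*\cL_{\bZ_2}[-n]$. Proper
  base change now gives \eqref{eqn:prodL}.
\end{proof}

For each $w\in W^P$ we fix Bott--Samelson resolutions $f_w:Z_w\to X_w$ and
$f^w:Z^w\to X^w$, equivariant for $B$ and $B^-$, respectively. They are
isomorphisms over the open cells, and the inverse images of the boundaries
are simple normal crossing divisors $D_w$ and $D^w$. Put
\[
  \bZ_w=(Z_w,D_w,\emptyset)\quad\text{and}\quad
  \bZ^w=(Z^w,\emptyset,D^w)\,,
\]
so that $\MC_!(C_w)=f_{w*}[\bZ_w]$ and $\MC_*(C^w)=f^w_*[\bZ^w]$.

Let $a\mapsto\ov a$ be the ring involution that dualizes equivariant vector
bundles and replaces $q$ by $q^{-1}$. It preserves $R$.

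\begin{lemma}\label{lemma:dual}
  Let $\bZ$ be a projective log triple of dimension $m$ and $f:Z\to X$ an
  equivariant map. Then for $u\in W^P$ we have
  \[
    \langle f_*[\bZ^\vee],S^u_!\rangle=
    q^{m-\ell(u)}\,\ov{\langle f_*[\bZ],S^u\rangle}\,.
  \]
\end{lemma}
\begin{proof}
  Let ${\mathbb D}(a)=(-1)^n\,\ov a\cdot[\omega_X]$ denote Serre duality. The
  wedge product identifies the Serre dual of the bundle
  $\Omega^p_Z(\log D)(-D')$ with $\Omega_Z^{m-p}(\log D)(-D'')$. Since
  duality commutes with $f_*$, we obtain
  ${\mathbb D}f_*[\bZ]=q^{-m}f_*[\bZ^\vee]$. Applying this to $\bZ^u$ and to
  $(X,\emptyset,\emptyset)$ and taking the quotient gives
  $\ov{S^u}=q^{\ell(u)}S^u_!$. The lemma now follows from the identity
  $\ov{\langle a,b\rangle}=\langle{\mathbb D}a,\ov b\rangle$.
\end{proof}

The bounds on $k$ in the definition of $\cP_d$ will come from the following
observation.

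\begin{lemma}\label{lemma:bounds}
  Let $c$ be a finite sum of basic terms. If $c$ and $q^d\,\ov c$ are both
  regular at $q=0$, then both belong to $\cP_d$.
\end{lemma}
\begin{proof}
  For $z=e^{-\beta}$ we have
  \[
    \ov{\left(\frac{z-1}{1-qz}\right)}=q\,\frac{z-1}{1-qz}
    \quad\text{and}\quad
    \ov{\left(\frac{1-q}{1-qz}\right)}=z\,\frac{1-q}{1-qz}\,.
  \]
  Hence $c\mapsto q^d\,\ov c$ sends the term \eqref{eqn:term} to the basic
  term with the same $I$ and $J$, in which $k$ is replaced by $d+|I|-k$ and
  each $s_\beta$ by $1-s_\beta$. Fix a real point of $T$ where $e^{-\beta}>1$
  for all $\beta\in\Phi^+$. As $q\to0^+$, the term \eqref{eqn:term} is
  asymptotic to a positive multiple of $q^k$. A sum of basic terms can
  therefore be regular at $q=0$ only if all of its exponents are
  non-negative. Apply this to $c$ and to $q^d\,\ov c$.
\end{proof}

\section{Equivariant Hodge modules}\label{sec:hodge}

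We use left $\cD$-modules. On a smooth variety of dimension $m$, the de Rham
complex $\DR(M)$ has the term $\Omega^i\otimes M$ in degree $i-m$. A good
filtration $F$ on $M$ induces the filtration on $\DR(M)$ whose $p$th piece
has terms $\Omega^i\otimes F_{p+i}M$. We need three results from Saito's
theory \cite{saito88,saito90}.

\smallskip

(H1) Let $\bZ$ be a log triple of dimension $m$. The perverse sheaf $\cL_\bZ$
underlies a mixed Hodge module whose $\cD$-module is
$\cN_\bZ=\cD_Z\otimes_{\cD_Z(\log D)}\O_Z(D'')$, filtered by the order of
differential operators. There are natural quasi-isomorphisms
\[
  \gr^F_{-p}\DR(\cN_\bZ)\simeq\Omega^p_Z(\log D)(-D')\,[m-p]\,.
\]
See \cite[3.11]{saito90}. Locally $\cN_\bZ$ is an external product of the
modules $\cD/\cD\partial$, $\cD/\cD x\partial$, and $\cD/\cD\partial x$ on a
line, which reduces the case of a general triple to the cases $D'=\emptyset$
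and $D''=\emptyset$.

\smallskip

(H2) The filtered direct image of a mixed Hodge module under a projective
morphism $\pi$ is strict. Its cohomology modules underlie mixed Hodge
modules, and they correspond to the perverse cohomology sheaves of the
topological direct image. The functor $\gr^F_p\DR$ transforms the filtered
direct image into $R\pi_*$. See \cite[2.3.7]{saito88} and
\cite[2.14]{saito90}.

\smallskip

(H3) Let $(M,F)$ underlie a mixed Hodge module on $\C^N$, let $x$ be a
coordinate, and put $\partial=\partial/\partial x$. Let $V^\bullet M$ be the
Kashiwara--Malgrange filtration along $x=0$. It is decreasing, exhaustive,
and discretely indexed by $\Q$, with $x\partial-\alpha$ nilpotent on
$\gr_V^\alpha M$. The maps
\begin{align*}
  x&:F_pV^\alpha M\to F_pV^{\alpha+1}M &&\text{for $\alpha>-1$,}\\
  \partial&:F_p\gr_V^\alpha M\to F_{p+1}\gr_V^{\alpha-1}M &&\text{for $\alpha<0$}
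\end{align*}
are bijective. Up to a shift of $F$, the modules
$\bigoplus_{-1<\alpha\leq0}\gr_V^\alpha M$ and $\gr_V^{-1}M$ underlie mixed
Hodge modules on the hyperplane $x=0$, namely the nearby cycles and the
unipotent vanishing cycles. See \cite[\S3.1, \S3.2]{saito88} and
\cite[\S2]{saito90}.

\smallskip

Call $(M,F)$ a {\em Hodge summand} if it is a direct summand of a filtered
$\cD$-module that underlies a mixed Hodge module. The $V$-filtration is
preserved by all $\cD$-linear maps. Therefore the bijections in (H3) hold for
any Hodge summand, and each $\gr_V^\alpha M$ with $-1\leq\alpha\leq0$ is
again a Hodge summand.

Now set $N=|\Phi^+|$, and let $E=\C^N$ be the $T$-module with coordinate
functions $x_\beta$ of character $e^{-\beta}$, for $\beta\in\Phi^+$. Suppose
that $(M,F)$ is a Hodge summand on a coordinate subspace of $E$, with an
algebraic action of $T$ compatible with $\cD$ and $F$. We identify $M$ with
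its module of global sections. Each $F_pM$ is finitely generated over the
polynomial ring. Its weight spaces thus have finite dimension, and its
weights lie in finitely many translates of the cone spanned by the negative
roots. This allows us to define the Hilbert series
\[ H(M)=\sum_p t^p\,\ch(\gr^F_pM)\,, \]
a Laurent series in $t$ whose coefficients are formal characters.

\begin{lemma}\label{lemma:hilbert}
  Let $x$ be one of the coordinates, with character $z$. Then
  \[ H(M)=\sum_{-1\leq\alpha\leq0}H(\gr_V^\alpha M)\,g_\alpha(z)\,, \]
  where the sum is finite and
  \[
    g_0(z)=\frac1{1-z}\,,\qquad g_{-1}(z)=\frac1{1-t/z}\,,\qquad
    g_\alpha(z)=\frac{1-t}{(1-z)(1-t/z)}\quad(-1<\alpha<0)\,.
  \]
\end{lemma}
\begin{proof}
  The $V$-filtration is $T$-stable because it is unique. Fix $p$ and a weight
  space of $F_pM$. This space is contained in $V^\alpha M$ for
  $\alpha\ll0$. It meets $V^\alpha M$ trivially for $\alpha\gg0$, since
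  $F_pV^{r}M=x^rF_pV^0M$ for integers $r\geq0$ and the weights of $F_pM$ are
  bounded as above. Consequently $H(M)$ is the sum of the Hilbert series of
  all the $\gr_V^\alpha M$, $\alpha\in\Q$.

  By (H3), multiplication by $x^r$ identifies $\gr_V^\alpha M$ with
  $\gr_V^{\alpha+r}M$ when $\alpha>-1$, and multiplies the Hilbert series by
  $z^r$. Likewise $\partial^r$ identifies $\gr_V^\alpha M$ with
  $\gr_V^{\alpha-r}M$ when $\alpha<0$, and multiplies the series by
  $(t/z)^r$. The non-negative integers therefore contribute
  $H(\gr_V^0M)g_0(z)$, and the negative integers contribute
  $H(\gr_V^{-1}M)g_{-1}(z)$. For $-1<\alpha<0$, the coset $\alpha+\Z$
  contributes $H(\gr^\alpha_VM)$ times
  \[ \frac1{1-z}+\frac{t/z}{1-t/z}=g_\alpha(z)\,. \qedhere \]
\end{proof}

In the next statement, $K_T(E)$ is identified with $R$ by restriction to the
origin. Thus $\lambda(\Omega_E)=\prod_{\beta\in\Phi^+}(1-qe^{-\beta})$.

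\begin{prop}\label{prop:affine}
  Let $\bY$ be a log triple and $\pi:Y\to E$ an equivariant projective
  morphism. If $R\pi_*\cL_\bY$ is a perverse sheaf, then
  \[ (-1)^{\dim Y-N}\,\pi_*[\bY]/\lambda(\Omega_E) \]
  is a finite sum of basic terms.
\end{prop}
\begin{proof}
  By (H2) and the hypothesis, the filtered direct image of $\cN_\bY$ is a
  single filtered module $(M,F)$, which underlies a mixed Hodge module on
  $E$. The formula in (H1) shows that $\cN_\bY$ is a strongly $T$-equivariant
  $\cD$-module with a $T$-stable filtration, and these properties pass to the
  direct image. Strong equivariance of $M$ means that each $\xi$ in the Lie
  algebra of $T$ acts on $M$ by the differential operator
  \begin{equation}\label{eqn:euler}
    -\sum_{\beta\in\Phi^+}\beta(\xi)\,x_\beta\partial_\beta\,.
  \end{equation}
  The quasi-isomorphisms in (H1) and (H2) are natural, so they are
  equivariant.

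  Put $t=q^{-1}$. We compute $\sum_pt^p[\gr^F_p\DR(M)]$ in two ways. By (H1)
  and (H2) it is equal to $(-1)^{\dim Y}\pi_*[\bY]$. By the definition of the
  de Rham complex it is equal to
  $(-1)^N\lambda(\Omega_E)\sum_pt^p[\gr^F_pM]$. The class of an equivariant
  coherent sheaf on $E$ is the character of its global sections times
  $\prod_\beta(1-e^{-\beta})$. It follows that
  \begin{equation}\label{eqn:series}
    (-1)^{\dim Y-N}\,\pi_*[\bY]/\lambda(\Omega_E)
    =H(M)\prod_{\beta\in\Phi^+}(1-e^{-\beta})\,.
  \end{equation}
  Here we regard $R$ as a subring of $K_T(\mathrm{pt})((t))$.

  Choose any order of the positive roots, and apply Lemma
  \ref{lemma:hilbert} to the coordinates in that order. For each vector
  $\alpha=(\alpha_\beta)$ with rational entries in $[-1,0]$, we obtain a
  finite dimensional filtered $T$-module
  \[
    M_\alpha=\gr_V^{\alpha_{\beta_N}}\cdots\,\gr_V^{\alpha_{\beta_1}}M\,.
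  \]
  Only finitely many of these are non-zero, and
  $H(M)=\sum_\alpha H(M_\alpha)\prod_\beta g_{\alpha_\beta}(e^{-\beta})$.

  Each operator $x_\beta\partial_\beta$ preserves all of the successive
  $V$-filtrations, and $x_\beta\partial_\beta-\alpha_\beta$ is nilpotent on
  $M_\alpha$. These operators commute, and $T$ acts semisimply. We conclude
  from \eqref{eqn:euler} that $T$ acts on $M_\alpha$ by the single character
  $e^{-\sum\alpha_\beta\beta}$. In particular, $\sum\alpha_\beta\beta$ lies
  in the root lattice if $M_\alpha\neq0$. With
  $h^p_\alpha=\dim\gr^F_pM_\alpha$, the right side of \eqref{eqn:series}
  becomes
  \begin{equation}\label{eqn:formula}
    \sum_{\alpha,\,p}h^p_\alpha\,q^{-p}
    \prod_{\beta\in\Phi^+}\varphi_{\alpha_\beta}(e^{-\beta})\,,
  \end{equation}
  where $\varphi_a(z)=z^a(1-z)g_a(z)$. Explicitly,
  \[
    \varphi_0(z)=1\,,\qquad
    \varphi_{-1}(z)=q\,\frac{z-1}{1-qz}\,,\qquad
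    \varphi_a(z)=z^{a+1}\,\frac{1-q}{1-qz}\quad(-1<a<0)\,.
  \]
  Each product in \eqref{eqn:formula} is therefore a basic term, with
  $I=\{\beta\mid\alpha_\beta=-1\}$, $J=\{\beta\mid-1<\alpha_\beta<0\}$, and
  $s_\beta=\alpha_\beta+1$.
\end{proof}

\begin{example}
  The same computation applies to any torus acting on a line, and it shows
  where the three factors come from. Let $z$ be the character of the
  coordinate $x$. The identity map of the line gives $1$, and the inclusion
  of the origin gives $(z-1)/(1-qz)$. The double cover $x=v^2$ gives
  \[
    \frac{(1+z^{1/2})(1-qz^{1/2})}{1-qz}=1+z^{1/2}\,\frac{1-q}{1-qz}\,.
  \]
  In general, the set $J$ records non-trivial monodromy.
\end{example}

\section{Proof of the expansion theorem}\label{sec:expand}

We will use Artin's vanishing theorem in the following form
\cite[\S4.1]{BBD}. If $g$ is an affine morphism and $\cF$ is perverse, then
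$Rg_*\cF\in{}^pD^{\leq0}$ and $Rg_!\cF\in{}^pD^{\geq0}$. If $g$ is also an
immersion, then both complexes are perverse.

\begin{thmIIa}
  Let $\bZ$ be a projective log triple of dimension $m$ and $f:Z\to X$ an
  equivariant map. Assume that $Rf_*\cL_\bZ\cong i_!\cF_0$, where
  $i:A\to X$ is the inclusion of a locally closed affine subvariety and
  $\cF_0$ is a perverse sheaf on $A$. Let $u\in W^P$ and set $d=m-\ell(u)$.
  Then
  \[
    (-1)^d\,\langle f_*[\bZ],S^u\rangle\in\cP_d
    \quad\text{and}\quad
    (-1)^d\,\langle f_*[\bZ^\vee],S^u_!\rangle\in\cP_d\,.
  \]
\end{thmIIa}
\begin{proof}
  Let $T$ act on the unipotent radical $U$ of $B$ by conjugation. The product
  of the root subgroups identifies $U$ equivariantly with the space $E$ of
  Section \ref{sec:hodge}. Consider the log triple
  $\bZ_2=(U\times Z^u,\emptyset,U\times D^u)$ and the equivariant map
  \[ a:U\times Z^u\to X\,,\qquad a(g,z)=g\cdot f^u(z)\,. \]
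  Every stratum of $\bZ^u$ is stable under $B^-$, and the Lie algebras of $U$
  and $B^-$ span that of $G$. Hence $a$ is smooth on every stratum of
  $\bZ_2$. Its relative dimension is $\delta=N-\ell(u)$.

  By Lemma \ref{lemma:product}, the fiber product
  \[ Y=Z\times_X(U\times Z^u) \]
  carries a log triple $\bY$ of dimension $N+d$. Let $p_2:Y\to U\times Z^u$
  and $\pi:Y\to U$ be the projections. The map $\pi$ is projective.

  We first compute $\pi_*[\bY]$. Equation \eqref{eqn:prodK} gives
  \[
    p_{2*}[\bY]=\lambda(\Omega_U)\cdot[\bZ^u]\cdot
    a^*\bigl(f_*[\bZ]/\lambda(\Omega_X)\bigr)\,.
  \]
  Pushing forward along the flat proper map $U\times Z^u\to U$ commutes with
  restriction to $1\in U$, and over this point $a$ is equal to $f^u$. By the
  projection formula we obtain
  \begin{equation}\label{eqn:push}
    \pi_*[\bY]/\lambda(\Omega_U)=\langle f_*[\bZ],S^u\rangle\,.
  \end{equation}

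  Next we show that $R\pi_*\cL_\bY$ is perverse. The complex
  $\cF=Rf_*\cL_\bZ$ is perverse, since $i$ is an affine immersion. Let
  $k:U\times C^u\to U\times Z^u$ be the open inclusion. The map $ak$ is
  smooth of relative dimension $\delta$, so $\cF_1=(ak)^*\cF[\delta]$ is a
  perverse sheaf on $U\times C^u$. By \eqref{eqn:prodL} we have
  \begin{equation}\label{eqn:first}
    Rp_{2*}\cL_\bY\cong a^*\cF\otimes Rk_*\Q\,[\delta]\,.
  \end{equation}
  On the other hand, $\cL_\bY$ is the derived direct image of its restriction
  to $p_2^{-1}(U\times C^u)$. Restricting \eqref{eqn:first} to $U\times C^u$
  therefore gives a second description,
  \begin{equation}\label{eqn:second}
    Rp_{2*}\cL_\bY\cong Rk_*\cF_1\,.
  \end{equation}

  It follows from \eqref{eqn:second} that $R\pi_*\cL_\bY$ is the direct image
  of $\cF_1$ under the affine morphism $U\times C^u\to U$. Thus
  $R\pi_*\cL_\bY\in{}^pD^{\leq0}$.

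  For the opposite inequality, let $b:U\times Z^u\to U\times X$ be the proper
  map $b(g,z)=(g,a(g,z))$, and set $\cH=Rb_*Rp_{2*}\cL_\bY$. The composition
  $bk$ is an immersion of an affine variety, so $\cH$ is perverse by
  \eqref{eqn:second}. By \eqref{eqn:first} and the projection formula, $\cH$
  is a tensor product in which one factor is the pullback of $\cF$ to
  $U\times X$. Its stalks therefore vanish outside $U\times A$. In
  particular $\cH$ is supported on $U\times\ov A$, in which $U\times A$ is
  open. We deduce that the restriction $\cH_0$ of $\cH$ to $U\times A$ is
  perverse, and that $\cH$ is the extension by zero of $\cH_0$. Since $X$ is
  projective, we get
  \[ R\pi_*\cL_\bY\cong R\rho_!\,\cH_0\,, \]
  where $\rho:U\times A\to U$ is the projection. This map is affine, so
  $R\pi_*\cL_\bY\in{}^pD^{\geq0}$, as required.

  Proposition \ref{prop:affine} and \eqref{eqn:push} now show that
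  $c=(-1)^d\langle f_*[\bZ],S^u\rangle$ is a finite sum of basic terms. By
  Lemma \ref{lemma:dual} we have
  $q^d\,\ov c=(-1)^d\langle f_*[\bZ^\vee],S^u_!\rangle$. Both pairings are
  regular at $q=0$, so Lemma \ref{lemma:bounds} completes the proof.
\end{proof}

To interpret these pairings as coefficients, we need the Richardson
varieties. The strata of $\bZ_w$ are stable under $B$, and those of $\bZ^v$
are stable under $B^-$, so they are transverse over $X$. Let $\bZ^v_w$ be the
log triple on $Z_w\times_XZ^v$ given by Lemma \ref{lemma:product}, and let
$f$ be its map to $X$. It is empty or of dimension $\ell(w)-\ell(v)$.
Applying \eqref{eqn:prodK} to it and to its opposite gives
\begin{equation}\label{eqn:richardson}
  f_*[\bZ^v_w]=\MC_!(C_w)\cdot S^v\quad\text{and}\quad
  f_*[(\bZ^v_w)^\vee]=\MC_*(C_w)\cdot S^v_!\,.
\end{equation}

The following orthogonality is known \cite{AMSS,MNS}. We include a proof in
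our conventions.

\begin{lemma}\label{lemma:orth}
  We have $\langle\MC_!(C_w),S^v\rangle=\langle\MC_*(C_w),S^v_!\rangle
  =\delta_{vw}$.
\end{lemma}
\begin{proof}
  By Lemma \ref{lemma:dual} it is enough to treat the first pairing, which by
  \eqref{eqn:richardson} is the Euler characteristic of $[\bZ^v_w]$. If
  $v=w$, then $\bZ^v_w$ is a reduced point and the pairing is $1$.

  Suppose that $v\neq w$. The complex $\cL_{\bZ^v_w}$ is the direct image of
  its restriction to $f^{-1}(C^v)=Z_w\times_XC^v$. Up to a shift, its
  cohomology is therefore that of $C^v$ with coefficients in the extension by
  zero of the constant sheaf on $C_w\cap C^v$. This sheaf is $T$-equivariant,
  and a one-parameter subgroup of $T$ contracts $C^v$ to its fixed point. So
  the cohomology is the stalk at that point, which is zero. By (H1) and (H2),
  all the sheaves $\Omega^p(\log D)(-D')$ of the triple have vanishing
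  cohomology, and the pairing is zero.
\end{proof}

As $K_T(X)$ is free of rank $|W^P|$, the lemma also shows that each of the
four families in its statement is a basis.

\begin{proof}[Proof of Theorem \ref{thm:expand}]
  Take $\bZ=(Z,D,\emptyset)$, where $Z$ is the compactification of $A$ used
  in the introduction. Then $Rf_*\cL_\bZ=i_!\Q_A[m]$, so Theorem $2'$
  applies. By Lemma \ref{lemma:orth} we have
  $c_u=\langle f_*[\bZ],S^u\rangle$ and
  $c'_u=\langle f_*[\bZ^\vee],S^u_!\rangle$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By Lemma \ref{lemma:orth} and \eqref{eqn:richardson}, we have
\[
  c^w_{uv}=\langle\MC_!(C_w),S^u\cdot S^v\rangle
  =\langle f_*[\bZ^v_w],S^u\rangle\,.
\]
In the same way, the corresponding structure constant for the basis
$\{S^w_!\}$ is equal to $\langle f_*[(\bZ^v_w)^\vee],S^u_!\rangle$. It
remains to verify the hypothesis of Theorem $2'$ for $\bZ^v_w$, which has
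dimension $m=\ell(w)-\ell(v)$.

Take $A=C_w$, an affine space. The complement of the divisor $D'$ of
$\bZ^v_w$ is $f^{-1}(C_w)$, and $f$ maps the complement of $D'+D''$
isomorphically onto $C_w\cap C^v$. It follows that
\[ Rf_*\cL_{\bZ^v_w}\cong i_!\,R\iota_*\Q\,[m]\,, \]
where $\iota:C_w\cap C^v\to C_w$ is the inclusion. The variety $C_w\cap C^v$
is smooth and affine of dimension $m$, so $R\iota_*\Q[m]$ is perverse. Theorem
$2'$ therefore applies with $d=\ell(w)-\ell(u)-\ell(v)$, and this proves
Theorem \ref{thm:main}. \qed

\medskip

The proof expresses $(-1)^dc^w_{uv}$ by the formula \eqref{eqn:formula}, in
which $M$ is the Hodge module on $U$ formed from the intersections
$C_w\cap C^v\cap gC^u$. We now record three specializations. Throughout,
$d=\ell(w)-\ell(u)-\ell(v)$.

\begin{cor}\label{cor:K}
  The coefficient of $[\O_{X^w}]$ in $[\O_{X^u}]\cdot[\O_{X^v}]\in K_T(X)$ is
  equal to $(-1)^d$ times a sum of products
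  \[ e^{-\gamma}\prod_{\beta\in I}(e^{-\beta}-1)\,, \]
  where $I$ is a set of at least $-d$ distinct positive roots, and $\gamma$
  is an element of the root lattice of the form
  $\sum_{\beta\in\Phi^+\smallsetminus I}s_\beta\,\beta$ with
  $0\leq s_\beta<1$. The same holds for the coefficient of $[\O_{X_u}]$ in
  $[\O_Y]$, with $d=\dim Y-\ell(u)$, whenever $Y\subset X$ is a $T$-stable
  closed irreducible subvariety with rational singularities.
\end{cor}
\begin{proof}
  At $q=0$, the class $\MC_*(A)$ is $f_*[\O_Z]$. This equals $[\O_{\ov A}]$
  when $\ov A$ has rational singularities, as Schubert varieties do
  \cite{ramanathan}. The first statement is thus the case $q=0$ of Theorem
  \ref{thm:main}. For the second, apply Theorem \ref{thm:expand} to a
  non-empty $T$-stable affine open subset $A$ of the smooth locus of $Y$,
  which exists by Sumihiro's theorem \cite{sumihiro}.
\end{proof}

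Each $\gamma$ in Corollary \ref{cor:K} is a non-negative integer combination
of the simple roots $\alpha_i$. The products in the corollary are therefore
polynomials in the $e^{-\alpha_i}-1$ with non-negative coefficients, and we
recover the positivity of \cite{AGM} for structure sheaves.

Let $s^w=f^w_*\bigl(c(T_{Z^w}(-\log D^w))\bigr)/c(T_X)$ be the equivariant
Segre--Schwartz--MacPherson class of $C^w$. It lies in a localization of
$H_T^*(X)$. Write $s^u\cdot s^v=\sum_w\sigma^w_{uv}\,s^w$.

\begin{cor}\label{cor:H}
  There are integers $a_I\geq0$ such that
  \[
    (-1)^d\,\sigma^w_{uv}=\sum_{I\subset\Phi^+,\ |I|\geq-d}a_I\,
    \prod_{\beta\in I}\frac{-\beta}{1+\beta}\,.
  \]
\end{cor}
\begin{proof}
  Substitute $e^{-\tau}$ for $q$ and $e^{\tau\beta}$ for $e^\beta$, and let
  $\tau\to0$. A factor $1-qe^{-\mu}$ is asymptotic to $\tau(1+\mu)$, and a
  factor $1-e^{-\mu}$ is asymptotic to $\tau\mu$. The localization formula on
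  $Z^w$ then shows that the restriction of $S^w$ to any fixed point tends to
  that of $s^w$. These restrictions form a triangular matrix whose diagonal
  entries have non-zero limits, so $c^w_{uv}$ tends to $\sigma^w_{uv}$. In
  the term \eqref{eqn:term}, the monomial $q^ke^{-\gamma}$ tends to $1$, the
  factor for $\beta\in I$ tends to $-\beta/(1+\beta)$, and the factor for
  $\beta\in J$ tends to $1+(-\beta)/(1+\beta)$. Expanding the product over
  $J$ gives the result.
\end{proof}

When $d\leq0$, the part of $\sigma^w_{uv}$ of degree $-d$ is the usual
structure constant of $H^*_T(X)$. By Corollary \ref{cor:H} it equals
$\sum_{|I|=-d}a_I\prod_{\beta\in I}\beta$. This is Graham's theorem
\cite{graham}, in a square-free form as in \cite{anderson}.

Finally, we may forget the torus by setting $e^\beta=1$. The terms with
$I\neq\emptyset$ then vanish, and the others become powers of $q$. Hence the
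non-equivariant constant $(-1)^dc^w_{uv}$ is a polynomial in $q$ of degree at
most $d$ with non-negative integer coefficients. This case is due to
Sch\"urmann, Simpson, and Wang \cite{SSW}. Its constant term gives Brion's
theorem.

\section{Splitting Segre classes}\label{sec:split}

In \cite[Thm.~4]{BKTY}, a Grothendieck polynomial is expanded into products
of stable Grothendieck polynomials in disjoint sets of variables, and the
coefficients are shown to alternate in sign. For single Grothendieck
polynomials, this expansion describes the restriction of a Schubert class to
an orbit of a Levi subgroup. The signs persist for motivic Segre classes,
equivariantly and in every Lie type.

Let $L\supset T$ be a Levi subgroup of $G$, and let $Y\subset X$ be the
$L$-orbit of a $T$-fixed point. Then $Y$ is a flag variety of $L$. We denote
by $Y_\mu$ its Schubert cells for the Borel subgroup $B\cap L$, and by
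$S^\mu_Y$ the motivic Segre classes of the opposite cells.

\begin{thm}\label{thm:split}
  For $w\in W^P$, write $S^w|_Y=\sum_\mu b_{w,\mu}\,S^\mu_Y$, and set
  $d=\dim Y_\mu-\ell(w)$. Then $(-1)^d\,b_{w,\mu}\in\cP_d$.
\end{thm}
\begin{proof}
  Lemma \ref{lemma:orth}, applied on $Y$, and the projection formula give
  $b_{w,\mu}=\langle\MC_!(Y_\mu),S^w\rangle$, where $Y_\mu$ is now regarded as
  a subvariety of $X$. It is smooth, affine, and $T$-stable, so Theorem
  \ref{thm:expand} applies.
\end{proof}

\begin{example}
  Fix integers $0=a_0<a_1<\dots<a_p$ and $r_j>a_j-a_{j-1}$. Let $X$ be the
  variety of flags $V_1\subset\dots\subset V_p$ in
  $\C^{r_1}\oplus\dots\oplus\C^{r_p}$ with $\dim V_j=a_j$. Embed
  \[ Y=\prod_{j=1}^p\Gr(a_j-a_{j-1},\C^{r_j}) \]
  in $X$ by sending $(W_1,\dots,W_p)$ to the flag with
  $V_j=W_1\oplus\dots\oplus W_j$. The cells of $Y$ are indexed by sequences
  of partitions $\mu=(\mu^1,\dots,\mu^p)$. After forgetting the torus,
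  Theorem \ref{thm:split} states that
  \[
    S^w|_Y=\sum_\mu(-1)^{|\mu|-\ell(w)}\,m_{w,\mu}(q)\,
    S^{\mu^1}\otimes\dots\otimes S^{\mu^p}\,,
  \]
  where each $m_{w,\mu}(q)$ is a polynomial of degree at most $|\mu|-\ell(w)$
  with non-negative integer coefficients.

  At $q=0$, the left side is the Grothendieck polynomial of $w$, with its
  $j$th block of variables evaluated at the $K$-theoretic Chern roots of
  $W_j^\vee$. The classes on the right side become products of stable
  Grothendieck polynomials in these blocks. Hence $m_{w,\mu}(0)$ is the
  absolute value of the quiver coefficient that occurs in
  \cite[Thm.~4]{BKTY} when the $y$ variables there are set to zero. That
  paper counts $m_{w,\mu}(0)$ by factorizations in the degenerate Hecke
  algebra. We do not know such a count for the other coefficients of
  $m_{w,\mu}(q)$.
\end{example}

\end{document}
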